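# Shorter picture hangings, and smaller monotone formulas for majority

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the $k$-out-of-$n$ picture-hanging puzzle with length $O(n^{6.5})$ for every $k$, improving Wästlund's $O(n^{7.004})$. The construction replaces probability amplification by networks that preserve the number of ones exactly. The same method gives monotone Boolean formulas of size $O(n^{4.64})$ for majority, improving Valiant's $O(n^{5.3})$. We also show that every solvable picture-hanging puzzle on $n$ nails has a solution of length $O(2^n/(\sqrt n\log n))$. This matches the lower bound of Demaine et al.

## 1. Introduction

A *picture hanging* on $n$ nails is a word $w$ in $x_1^{\pm1},\dots,x_n^{\pm1}$. Its length is denoted $|w|$. For a set $S$ of nails, let $w|_S$ be the element of the free group obtained by deleting all letters outside $S$. We say that $w$ *hangs on* $S$ if $w|_S\ne1$.

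The word *computes* the Boolean function that is true on the sets where it hangs. This function is monotone and is false on $\emptyset$. (The paper [2] uses the dual convention, recording the removed nails.) The *$k$-out-of-$n$ puzzle* asks for a word that falls exactly when at least $k$ nails are removed. Equivalently, the word must compute the threshold function $|S|\ge t$, where $t=n-k+1$.

### Previous results

Demaine, Demaine, Minsky, Mitchell, Rivest and Pătraşcu [2] proved that every monotone function that is false on $\emptyset$ is computed by a word. They also proved that threshold functions have words of polynomial length, with an exponent above $10^6$. The best bounds I know of are the following.

* **Thresholds.** Wästlund [10] obtained length $O(n^{7.004})$ for all $k$. Verhoeff [9] gave shorter explicit words for $k=2$ and $k=n-2$, and found that the 2-out-of-4 puzzle has optimal length 16. For $k=1$ the optimal length is $\Theta(n^2)$, by Gartside and Greenwood [3].
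* **Arbitrary functions.** Almost all monotone functions require length $\Omega(2^n/(\sqrt n\log n))$ [2, Theorem 6]. Wästlund's general construction [10], together with Sperner's theorem, gives $O(n^{3/2}2^n)$.
* **Monotone formulas.** Valiant [8] proved that majority has monotone formulas of size $O(n^{5.3})$ and depth $5.3\log_2n+O(1)$. Wästlund's threshold construction adapts Valiant's method.

### New results

All implied constants in these theorems are absolute.

**Theorem 1.** For all $1\le k\le n$, the $k$-out-of-$n$ puzzle has a solution of length $O(n^{6.5})$.

**Theorem 2.** For all $1\le t\le n$, the function "at least $t$ of $n$ inputs are 1" has a formula over binary AND and OR of size $O(n^{4.64})$ and depth at most $4.64\log_2n+O(1)$.

**Theorem 3.** Every monotone function of $n\ge2$ variables that is false on $\emptyset$ is computed by a word of length $O(2^n/(\sqrt n\log n))$.

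By the lower bound of [2], Theorem 3 is optimal up to a constant factor, both in the worst case and for almost all monotone functions. Theorems 1 and 2 are not claimed to be optimal. Like the results they improve, they are proved by the probabilistic method.

### Method and credit

We pass the $n$ inputs through a network that preserves the number of ones. On a random input with exactly $t$ ones, all but about $n^{1-\rho}$ of its outputs are predictable, for a constant $\rho>0$. We check that the outputs predicted to be 1 really are 1, discard those predicted to be 0, and recurse on the rest.

The resulting formula never accepts an input with fewer than $t$ ones, so an OR of $O(n)$ random copies is exactly correct. The checks are cheap because most of them are made early in the recursion, on small subformulas.

Recursing on the outputs of a butterfly network is an idea from the average-case sorting networks of Leighton and Plaxton [5]. The predictability of the outputs is Arıkan's polarization phenomenon [1], which we estimate with potential functions in the style of [4, 6]. Conjugating words to prevent cancellation is an idea of Wästlund [10]. The proof of Theorem 3 follows the tradition of Lupanov's formula synthesis and of Pippenger's work on monotone functions [7].

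## 2. Combining words

Write $[a,b]=aba^{-1}b^{-1}$. Call a list $a_1,\dots,a_L$ of free-group elements *independent* if its nontrivial entries are distinct and freely generate a subgroup. Words in pairwise disjoint alphabets are independent.

We use the following immediate **substitution principle**. Let $W$ be a word in $L$ letters and let $I=\{j:a_j\neq1\}$.

* If $W$ does not hang on $I$, then $W(a_1,\dots,a_L)=1$.
* If $W$ hangs on $I$ and the list is independent, then $W(a_1,\dots,a_L)\ne1$.

Thus, on disjoint alphabets, a product computes OR and a commutator computes AND. A balanced tree of commutators on a nonempty set $U$ of nails gives a word $\Lambda(U)$ of length at most $2|U|^2$ that hangs exactly on the supersets of $U$.

If $\mathcal M$ is an antichain of nonempty sets, then

$$\prod_{U\in\mathcal M}\Lambda(U)\tag{1}$$

hangs exactly on the sets containing a member of $\mathcal M$ [10]. Indeed, on a member of $\mathcal M$ exactly one factor survives, and hanging is monotone.

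The next lemma handles overlapping alphabets.

**Lemma 4.** Let $a_1,\dots,a_L$ be words on $n$ nails, and let $N\ge\log_2L$ be a positive integer. There are random conjugates $b_j$ of $a_j$, with $|b_j|\le|a_j|+4nN$, having the following property. For every $S$ with $|S|\ge2$, the list $(b_j|_S)_j$ is independent with probability at least $1-2L2^{-N}$.

*Proof.* Let $\mathcal G$ consist of the $2^N$ products of $N$ factors, each factor being $x_1\cdots x_n$ or $x_n\cdots x_1$. Fix distinct $g_1,\dots,g_L\in\mathcal G$, choose $h\in\mathcal G$ uniformly, and put
$$b_j=g_jha_jh^{-1}g_j^{-1}.$$
Restrict all words to $S$. Since $|S|\ge2$, the members of $\mathcal G$ remain distinct positive words of equal length. Below, first and last letters refer to reduced forms.

An element $a\ne1$ has a reduced form $cdc^{-1}$ with $d$ cyclically reduced. Its positive powers $cd^ec^{-1}$ all have the same first letter.

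Suppose $hah^{-1}$ begins with a negative letter. Then so does $ha^eh^{-1}$ for every $e\ge1$. Taking $e$ large shows that $h^{-1}$ is a prefix of the infinite word $cddd\cdots$. This holds for at most one $h\in\mathcal G$.

Apply this observation to each nontrivial $a_j$ and its inverse. With probability at least $1-2L2^{-N}$, every nonzero power of every nontrivial $a_j'=ha_jh^{-1}$ begins with a positive letter and ends with a negative letter. For $i\ne j$, the element $g_i^{-1}g_j$ begins with a negative letter and ends with a positive letter.

Now consider a nonempty product of nonzero powers of nontrivial $b_j$'s, with consecutive indices distinct. It equals
$$g_{j_1}\,(a_{j_1}')^{e_1}\,(g_{j_1}^{-1}g_{j_2})\,(a_{j_2}')^{e_2}\cdots(a_{j_l}')^{e_l}\,g_{j_l}^{-1}.$$
There is no cancellation between the displayed factors, so the product is nontrivial. ∎

**Corollary 5.** Suppose none of $a_1,\dots,a_L$ hangs on a single nail. Then the OR of their functions is computed by a word of length
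$$\sum_j|a_j|+O\big(Ln(n+\log L)\big).$$

*Proof.* Take $N=n+2+\lceil\log_2L\rceil$. By a union bound, some outcome of Lemma 4 gives independence for all $S$ with $|S|\ge2$. Use the word $b_1\cdots b_L$. ∎

## 3. A network that preserves the number of ones

### Two cost models

A formula is a tree of gates whose leaves are variables or the constant 0. Each input position of a gate has a weight. A leaf has cost 1, and a formula rooted at a gate has cost equal to the weighted sum of the costs of its inputs.

In the **Boolean model**, the gates are binary AND and OR, and all weights are 1. Cost is then ordinary formula size. We put
$$r=2,\qquad T_1=\mathrm{OR},\qquad T_2=\mathrm{AND},\qquad (c_1,c_2)=(2,2).$$

In the **word model**, the gates are the words $ab$, $[a,b]$ and
$$
\begin{aligned}
T_1&=abcd,\\
T_2&=abcd\,a^{-1}b^{-1}c^{-1}d^{-1},\\
T_3&=[b,a]\,d^{-1}c^{-1}ab\,[c,d]\,a^{-1}b^{-1}dc,\\
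T_4&=[[a,b],[c,d]].
\end{aligned}
$$
The weight of an input is the number of occurrences of its letter, with either sign. We put $r=4$ and $(c_1,c_2,c_3,c_4)=(4,8,16,16)$.

In both models, $T_i$ has total weight $c_i$ and computes "at least $i$ of the $r$ inputs are 1". Only the word $T_3$ needs comment. The existence of such a word of length 16 is due to Verhoeff [9]. To check this one, note that
$$T_3=\big[[b,a],d^{-1}c^{-1}\big]\cdot(dc)^{-1}\big[[d,c],ba\big](dc).$$
The two factors compute $a\wedge b\wedge(c\vee d)$ and $c\wedge d\wedge(a\vee b)$. Both vanish on any two nails, and exactly one survives on any three.

A formula is *read-once* if no variable appears twice. By the substitution principle, a read-once formula in the word model expands to a word that computes the same function and has length at most the formula's cost. Constant leaves become empty words.

### The network

Let $m>1$ be a power of $r$. We maintain $m$ formulas, divided into *bundles*. Initially there is one bundle, of depth 0, consisting of the variables $z_1,\dots,z_m$. In general, a bundle of depth $d$ consists of $m/r^d$ read-once formulas of identical shape on disjoint variables. Their common cost $\ell$ satisfies $\ell\ge r^d$.

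If a bundle has $\ell<m$, then $r^d<m$, so its size is divisible by $r$. Divide it into groups of $r$ formulas and apply each of $T_1,\dots,T_r$ to each group. Replace the bundle by $r$ bundles of depth $d+1$, the $i$th consisting of the $T_i$ outputs. These have cost $c_i\ell\geq r^{d+1}$.

When no bundle has $\ell<m$, we have read-once formulas $y_1,\dots,y_m$ with

$$m\le\operatorname{cost}(y_i)\le16m,\qquad \sum_{i=1}^m y_i(z)=\sum_{i=1}^m z_i\quad\text{for all }z\in\{0,1\}^m.\tag{2}$$

The identity holds because $T_1,\dots,T_r$ merely sort their inputs. In the Boolean model this is the butterfly network of depth $\log_2m$.

Let the inputs be independent, each equal to 1 with probability $p$, and put $p_i=\Pr(y_i=1)$. Call output $i$ *low* if $p_i<m^{-4}$, *high* if $p_i>1-m^{-4}$, and *active* otherwise.

We say that the model **polarizes at rate $\rho$** if, for all sufficiently large $m$, there are at most $m^{1-\rho}$ active outputs for every $p\in[0,1]$.

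From now on write $q=1-p$ and $f_i(p)=\Pr(\mathrm{Bin}(r,p)\ge i)$.

**Lemma 6.** Let $0<\rho_0<1/3$. Suppose a bounded continuous function $\varphi:(0,1)\to(0,\infty)$ satisfies

$$\sup_{0<p<1}\ \frac1r\sum_{i=1}^r c_i^{\rho_0}\,\frac{\varphi(f_i(p))}{\varphi(p)}<1.\tag{3}$$

Then the model polarizes at some rate $\rho>\rho_0$.

*Proof.* For $\sigma\in(\rho_0,1/3)$ define
$$(Qg)(p)=\frac1r\sum_i c_i^\sigma g(f_i(p)).$$
By (3), we can choose $\sigma$ so that $Q\varphi\le\lambda\varphi$ for some $\lambda<1$.

Put $\psi(p)=\big(\ln(1/\min(p,q))\big)^{-K}$, a bounded function for each $K>0$. As $p\to0$ we have $\ln f_i(p)/\ln p\to i$, and therefore
$$\frac{(Q\psi)(p)}{\psi(p)}\longrightarrow\frac1r\sum_i c_i^\sigma\, i^{-K}.$$
As $p\to1$, the same holds with $(r+1-i)^{-K}$ in place of $i^{-K}$. In both models every $c_i^\sigma$ is less than $r$. So we can fix $K$ large enough that both limits are below 1.

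It follows that $Q\psi\le\psi$ outside a compact subinterval of $(0,1)$. On that subinterval, $\eta Q\psi\le(1-\lambda)\varphi$ for a sufficiently small $\eta>0$. Hence the bounded function $\Phi=\varphi+\eta\psi$ satisfies $Q\Phi\le\Phi$ on all of $(0,1)$.

Fix $0<p<1$. During the construction of the network, consider the sum of
$$\operatorname{cost}(y)^\sigma\,\Phi(\Pr(y=1))$$
over the $m$ current formulas $y$. The values of the formulas within a bundle are independent and identically distributed. So $Q\Phi\le\Phi$ says that splitting a bundle does not increase this sum. By (2),
$$m^\sigma\sum_i\Phi(p_i)\le m\sup\Phi.$$
Every active output has $\Phi(p_i)\ge\eta(4\ln m)^{-K}$. There are therefore $O(m^{1-\sigma}\ln^Km)$ active outputs, uniformly in $p$. For $p\in\{0,1\}$ there are none. Any $\rho\in(\rho_0,\sigma)$ works. ∎

**Lemma 7.** In the word model, (3) holds with
$$\rho_0=2/11,\qquad\varphi(p)=p^{0.8}\,q^{0.58}\,e^{0.15p^2}.$$

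This explicit one-variable inequality is proved in Section 5.

## 4. Threshold functions

The *weight* of a Boolean vector is its number of ones.

**Proposition 8.** Suppose a model polarizes at rate $\rho\in(0,1)$, and let $\beta>\max(3,1/\rho)$. There is a constant $C$ such that, for all $1\le t\le n$, there is a random formula $F_{n,t}$ in $n$ variables with the following properties.

1. Every outcome rejects every input of weight less than $t$.
2. Each input of weight exactly $t$ is accepted with probability at least $1/2$.
3. Every outcome has cost at most $Cn^\beta$. In the Boolean model it also has depth at most $\beta\log_2n+C$.

*Proof.* We use induction on $n$. Let $n_0\ge4$ be a sufficiently large constant. For property 2 we prove that the rejection probability is at most $\sum_{n_0<j\le n}2/j^2$, which is less than $1/2$. For $n\le n_0$, use an exact formula in disjunctive normal form.

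*Construction.* Let $n>n_0$ and let $m<4n$ be the least power of $r$ with $m\ge n$. Append $m-n$ zeros to the variables, permute the $m$ entries uniformly at random, and feed them to the network.

Classify the outputs using $p=t/m$. Let $H$ be the set of high outputs and $J$ the set of active outputs. These sets depend only on $m$ and $t$. Put
$$n'=|J|\le m^{1-\rho}<n,\qquad t'=t-|H|.$$

Fix an input of weight $t$. The network then receives a uniformly random vector of weight $t$. This is the product distribution with parameter $p$, conditioned on having weight $t$. The conditioning event has probability at least $1/(m+1)$, because $t$ is a mode of $\mathrm{Bin}(m,t/m)$. So the probability that some high output is 0 or some low output is 1 is at most

$$(m+1)\cdot m\cdot m^{-4}\le2/n^2.\tag{4}$$

Outside this event, (2) shows that exactly $t'$ active outputs are 1. In particular, $0\le t'\le n'$. Using fresh randomness for the recursive call, define

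$$F_{n,t}=\Big(\bigwedge_{i\in H}y_i\Big)\wedge F_{n',t'}\big((y_i)_{i\in J}\big).\tag{5}$$

The conjunction over $H$ is a balanced binary tree. Omit it if $H=\emptyset$, and omit the recursive call if $t'=0$. These cases cannot both occur, since $t\ge1$.

*Correctness.* Suppose (5) accepts an arbitrary input. All $|H|$ high outputs are 1, and by induction at least $t'$ active outputs are 1. By (2), the input has weight at least $t$. This proves property 1. Property 2 follows from (4) and the induction hypothesis.

*Cost.* A balanced conjunction of at most $m$ variables costs at most $2m^2$. Substituting the $y_i$ for variables multiplies cost by at most $16m$. Thus (5) costs at most
$$16m\cdot2\big(2m^2+C(n')^\beta\big)\le64m^3+32C\,m^{1+\beta(1-\rho)}.$$
Both exponents are less than $\beta$, and $m<4n$. So we can choose $n_0$, independently of $C\ge1$, to make this at most $Cn^\beta$ for $n>n_0$.

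In the Boolean model the depth is at most
$$\log_2m+1+\max\{\log_2m,\ \beta(1-\rho)\log_2m+C\}.$$
This is likewise at most $\beta\log_2n+C$ once $n_0$ is large. Finally, choose $C$ to cover the cases $n\le n_0$. ∎

### Proof of Theorem 1

Put $t=n-k+1$. For $t=1$ use $x_1\cdots x_n$, and for bounded $n$ use (1). So assume that $t\ge2$ and $n>n_0$.

By Lemmas 6 and 7, Proposition 8 applies in the word model with some $\beta<11/2$. Sample $F=F_{n,t}$. By (5), it is an outer formula into which copies of the read-once formulas $y_i$ have been substituted. Let $L\le Cn^\beta$ be the number of these copies, and let $a_1,\dots,a_L$ be their expansions as words. Each $a_j$ computes the function of the corresponding $y_i$.

Give each of the $L$ positions in the outer formula its own new letter. The outer formula becomes read-once, so it expands to a word $W$ that computes it. Apply Lemma 4 to $a_1,\dots,a_L$ with $N=\lceil\log_2(4L)\rceil$, and set
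$$w=W(b_1,\dots,b_L).$$

If $a_j$ comes from $y_i$, then
$$|b_j|\le\operatorname{cost}(y_i)+4nN\le(1+4N)\operatorname{cost}(y_i),$$
because $\operatorname{cost}(y_i)\ge m\ge n$. Consequently
$$|w|\le(1+4N)\operatorname{cost}(F)=O(n^\beta\log n).$$

If $|S|<t$, then $F$ rejects $S$, and the substitution principle gives $w|_S=1$.

If $|S|=t$, then $F$ accepts $S$ with probability at least $1/2$. Given $F$, the list $(b_j|_S)_j$ is independent with probability at least $1/2$. So $w$ hangs on $S$ with probability at least $1/4$.

Take $3n$ independent samples of $w$. Since $2^n(3/4)^{3n}<1$, there is an outcome in which, for every $t$-set $S$, some sample hangs on $S$. No sample hangs on a smaller set. Corollary 5 combines the samples into a word that hangs exactly when $|S|\ge t$. Its length is
$$O(n^{\beta+1}\log n+n^3)=O(n^{6.5}).\qquad∎$$

### Proof of Theorem 2

Let $Z_0=p$, and let $Z_{d+1}$ be $Z_d^2$ or $2Z_d-Z_d^2$ with equal probability. We use the following result of Mondelli, Hassani and Urbanke. It is [6, Lemma 6], applied with small $\delta$ to the function constructed for the erasure channel in the proof of [6, Theorem 2].

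> For every $\alpha\in(0,1)$ there is a constant $C_\alpha$ such that, for all $p\in[0,1]$ and all $d$,
> $$\mathbb E\big[(Z_d(1-Z_d))^\alpha\big]\le C_\alpha2^{-d/3.639}.$$

In the Boolean model with $m=2^d$, the number $p_i$ for a uniformly random output $i$ has the distribution of $Z_d$. An active output has $p_i(1-p_i)\ge m^{-4}/2$. By Markov's inequality, there are at most $2C_\alpha m^{1-1/3.639+4\alpha}$ active outputs. Taking $\alpha$ small, we see that the model polarizes at some rate $\rho>1/3.64$.

Apply Proposition 8 with $\beta=3.64$, and take a balanced OR of $n$ independent samples. Since $\binom nt2^{-n}<1$, some outcome accepts every input of weight $t$. It is monotone and rejects all lighter inputs, so it computes the threshold function. Its size and depth are as claimed, and eliminating the constant leaves increases neither. ∎

**Remark.** The bound $O(n^5)$, which already improves on Valiant's, can be proved without [6]. Take $\rho_0=1/4$ and $\varphi=(pq)^{2/3}$ in Lemma 6. Condition (3) becomes $\sup G^3<2^{9/4}$, where
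$$G=(p(1+p))^{2/3}+(q(1+q))^{2/3}.$$
With $s=pq\le1/4$, Hölder's inequality gives
$$G^3\le\Big(\frac p{1+p}+\frac q{1+q}\Big)^2\big((1+p)^4+(1+q)^4\big)=\frac{(1+2s)^2(17-28s+2s^2)}{(2+s)^2}.$$
This is less than $4.75<2^{9/4}$. Indeed, $4.75(2+s)^2$ minus the numerator equals
$$(2-23.25s+76.75s^2)+100s(s-0.15)^2+4s^3(1-2s),$$
and the first bracket has negative discriminant. So Proposition 8 applies with $\beta=4$.

## 5. Proof of Lemma 7

Put $A_i(p)=f_i(p)/p$. Explicitly,
$$A_1=4-6p+4p^2-p^3,\quad A_2=6p-8p^2+3p^3,\quad A_3=4p^2-3p^3,\quad A_4=p^3.$$
Since $1-f_i(p)=f_{5-i}(q)$, we must show that $\sup R<1$, where
$$R(p)=\frac14\sum_{i=1}^4c_i^{2/11}\,A_i(p)^{0.8}\,A_{5-i}(q)^{0.58}\,\exp\big(0.15(f_i(p)^2-p^2)\big).$$
We bound $R$ directly near 0 and 1, evaluate it at 31 points, and use convexity between those points.

**Near the endpoints.** Suppose $s=\min(p,q)\le0.002$. Then
$$A_1(s)\le4,\qquad A_2(s)\le0.012,\qquad A_3(s),A_4(s)\le1.6\cdot10^{-5}.$$
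Also $A_i(1-s)\le1/0.998$ and $f_i(p)^2-p^2\le0.004$. These last two bounds together contribute a factor less than $1.003$ to each summand. Hence
$$R(p)\le1.003\,(0.9752+0.0107+0.0002)<0.99\qquad(p\le0.002),$$
$$R(p)\le1.003\,(0.9249+0.0319+0.0012)<0.99\qquad(p\ge0.998).$$

**On a grid.** Direct evaluation gives the following values, each to within $2\cdot10^{-4}$. In particular, $R<0.99$ at all 31 points.

| $p$ | $R(p)$ | $R(1-p)$ | $p$ | $R(p)$ | $R(1-p)$ |
|---|---|---|---|---|---|
| 0.002 | 0.9801 | 0.9496 | 0.17 | 0.9873 | 0.9875 |
| 0.007 | 0.9845 | 0.9670 | 0.21 | 0.9873 | 0.9877 |
| 0.016 | 0.9878 | 0.9795 | 0.25 | 0.9874 | 0.9880 |
| 0.03 | 0.9892 | 0.9866 | 0.30 | 0.9875 | 0.9884 |
| 0.05 | 0.9892 | 0.9892 | 0.35 | 0.9877 | 0.9886 |
| 0.07 | 0.9886 | 0.9892 | 0.40 | 0.9879 | 0.9887 |
| 0.10 | 0.9878 | 0.9883 | 0.45 | 0.9882 | 0.9887 |
| 0.13 | 0.9874 | 0.9877 | 0.50 | 0.9885 | 0.9885 |

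**Between grid points.** Let primes denote derivatives with respect to $x=\ln(p/q)$. Then $p'=pq$ and $(\ln q)''=-pq$.

Consider a nonzero polynomial
$$P=\sum_{j=0}^d\gamma_jp^jq^{d-j}=q^d\sum_{j=0}^d\gamma_je^{jx},\qquad\gamma_j\ge0.$$
Sums of log-convex functions are log-convex, so $(\ln P)''\ge-d\,pq$.

Both $A_i(p)$ and $A_{5-i}(q)$ have this form with $d=3$. The polynomial $f_i^2$ has it with $d=8$, so
$$(f_i^2)''\ge f_i^2\,(\ln f_i^2)''\ge-8pq.$$
Moreover, $(p^2)''=(4pq-2p^2)pq\le pq$. The logarithm of each summand of $R$ therefore has second derivative at least
$$-(3\cdot0.8+3\cdot0.58+9\cdot0.15)\,pq\ge-5.5\,pq.$$

Take an interval between consecutive grid points. Let $\Delta$ be its length in the variable $x$, and let $M$ be the maximum of $pq$ on it. Each summand of $R$, multiplied by $\exp(5.5Mx^2/2)$, is log-convex on the interval. Hence $\ln R+5.5Mx^2/2$ is convex there. Comparing it with its chord gives
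$$\ln R\le\ln0.99+5.5M\Delta^2/8.$$

All 30 intervals satisfy $M\Delta^2<0.0141$. The largest value, about $0.01403$, occurs on $[0.13,0.17]$ and its mirror image. Thus $R\le0.99\,e^{0.0097}<1$ throughout $(0,1)$. ∎

## 6. Arbitrary monotone functions

We now prove Theorem 3. By (1), we may assume that $n$ is large. Let $\mathcal M$ be the antichain of minimal sets on which the picture must hang.

We may also assume that $\mathcal M$ contains no singletons. A nail forming a singleton belongs to no other member of $\mathcal M$. So we can build a word for the other members, delete all such nails from it, and append each of them once.

Partition the nails into five blocks $Y_1,Y_2,X_1,X_2,X_3$, each of size within 1 of $n/5$. Put $Y=Y_1\cup Y_2$ and $X=X_1\cup X_2\cup X_3$.

Call a member of $\mathcal M$ *exceptional* if it meets some $X_i$ in fewer than two nails. There are $O(n2^{4n/5})$ exceptional members. Let $\mathcal M'$ consist of the others.

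### Step 1: group the members into patterns

By the theorems of Sperner and Dilworth, the subsets of $Y_i$ can be partitioned into $O(2^{|Y_i|}/\sqrt n)$ chains. Put $s=\lceil(\log_2n)/10\rceil$. Cut every chain into consecutive *segments* of $s$ sets, allowing the last segment to be shorter. This gives $O(2^{|Y_i|}/s)$ segments.

Identify a subset of $Y$ with its pair of intersections with $Y_1$ and $Y_2$. A *tile* is the product of a segment for $Y_1$ and a segment for $Y_2$. A *pattern* is a nonempty antichain contained in a tile.

If an antichain in a product of two chains is listed with its first coordinate increasing, then its second coordinate strictly decreases. This has two consequences.

* A pattern has at most $s$ members and is determined by its two projections. The total number of patterns is therefore at most $2^{|Y|}4^s=O(2^{|Y|}n^{1/5})$.
* If two chains have $a$ and $b$ segments, an antichain meets at most $a+b$ tiles in their product. Summing over pairs of chains, any antichain of subsets of $Y$ meets $O(2^{|Y|}/(s\sqrt n))$ tiles.

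For each $Z\subseteq X$, the family $\{U\subseteq Y:U\cup Z\in\mathcal M'\}$ is an antichain, and the tiles split it into patterns $P$. Let $\mathcal I$ be the set of all pairs $(P,Z)$ arising in this way. Then

$$\mathcal M'=\{U\cup Z:(P,Z)\in\mathcal I,\ U\in P\},\qquad|\mathcal I|=O\!\left(\frac{2^n}{\sqrt n\log n}\right).\tag{6}$$

We will spend four letters on each pair in $\mathcal I$, plus a lower-order overhead.

### Step 2: group the sets $Z$ into boxes

A *star* with core $K$ is a family of sets of the form $K\cup\{x\}$ with $x\notin K$. We claim that the subsets of $X_i$ of size at least two can be partitioned into $O(2^{|X_i|}\log n/n)$ stars.

Let $\nu=|X_i|$, and select each subset of $X_i$ independently with probability $4\ln\nu/\nu$. Whenever possible, assign a set to a selected core obtained by removing one of its elements. Make each unassigned set a one-member star.

A set of size at least $\nu/4$ is unassigned with probability at most $1/\nu$. By Hoeffding's inequality, the smaller sets form at most an $e^{-\nu/8}$ fraction of all subsets. So the expected number of stars is $O(2^\nu\log\nu/\nu)$, which proves the claim.

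A *box* is a product of three such stars, one for each $X_i$. Its core $K$ is the union of their cores and is nonempty. There are $O(2^{|X|}(\log n/n)^3)$ boxes. Every $Z$ occurring in $\mathcal I$ lies in exactly one box. There it is uniquely of the form $K\cup\{x,y,z\}$, with $x\in X_1$, $y\in X_2$ and $z\in X_3$ all outside $K$.

### Step 3: one word for each pattern and box

Fix a pattern $P$ and a box $B$ with core $K$. Let $E=E(P,B)$ be the set of triples $(x,y,z)$ representing those $Z\in B$ for which $(P,Z)\in\mathcal I$. Then
$$\sum_{P,B}|E(P,B)|=|\mathcal I|.$$
When $E\ne\emptyset$, define
$$u=\prod_{U\in P}\Lambda(U\cup K),\qquad v=\prod_{(x,y)}\Big[\,[x,y],\ \prod_{z:(x,y,z)\in E}z\,\Big],\qquad w_{P,B}=[u,v].$$
The outer product in $v$ runs over the pairs $(x,y)$ that occur in $E$.

By (1), $u$ hangs exactly on the sets containing $U\cup K$ for some $U\in P$.

The word $v$ hangs exactly on the sets containing a triple of $E$. On a set containing no such triple, every factor vanishes. On a triple of $E$, exactly one factor survives.

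The alphabets of $u$ and $v$ are disjoint. So $w_{P,B}$ hangs exactly on the sets containing some $U\cup Z$ with $U\in P$, $Z\in B$ and $(P,Z)\in\mathcal I$. Since $|u|\le2sn^2$ and $|v|\le8n^2+2|E|$, we have
$$|w_{P,B}|\le4|E(P,B)|+O(n^2\log n).$$

### Step 4: combine the words

Take all the words $w_{P,B}$, together with $\Lambda(U)$ for every exceptional member $U$. By (6), their OR is the required function. The number of these words is
$$L=O\big(2^{|Y|}n^{1/5}\cdot2^{|X|}(\log n/n)^3+n2^{4n/5}\big)=O\big(2^nn^{-14/5}\log^3n\big).$$
None of them hangs on a single nail. Corollary 5 combines them into one word of length
$$4|\mathcal I|+O(Ln^2\log n)=O\!\left(\frac{2^n}{\sqrt n\log n}\right)+O\!\left(\frac{2^n\log^4n}{n^{4/5}}\right)=O\!\left(\frac{2^n}{\sqrt n\log n}\right).\qquad∎$$
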